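\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ad}{ad}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
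\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Dc}{\check D}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\bY}{\overline Y}

\title[Subvarieties of $\cA_g$ and lifting to $\QQ$]
{Subvarieties of the moduli of abelian varieties and lifting to $\QQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every subvariety of the moduli space $\cA_g$ of
principally polarised abelian $g$-folds maps rationally onto a variety
of general type with fibres of dimension $O(g\log\log g)$. This is
sharp up to the factor $\log\log g$. Assuming the Bombieri--Lang
conjecture, we deduce that the number of principally polarised abelian
$g$-folds over $\FF_p$ that lift to $\QQ$ grows with $p$ with an
exponent between $3g-3$ and $O(g\log\log g)$. The previous upper
bounds for this exponent were quadratic in $g$. Under the same
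conjecture, for large $g$ almost all abelian $g$-folds over $\FF_p$
fail to lift to $\QQ$ even up to isogeny and with no condition on
polarisations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Which abelian varieties over a finite field come from abelian varieties
over $\QQ$ depends on the subvarieties of the coarse moduli space
$\cA_g$ that can carry a dense set of rational points. In this paper we
bound the dimension of such subvarieties and apply the bound to the
lifting problem.

\subsection{Lifting abelian varieties}
Say that a principally polarised abelian variety (ppav) over $\FF_p$
\emph{lifts to $\QQ$} if it is isomorphic to the reduction of a ppav
over $\QQ$ with good reduction at $p$. Let $N_g(p)$ be the number of
isomorphism classes of $g$-dimensional ppavs over $\FF_p$ that lift to
$\QQ$. The total number of classes has order $p^{g(g+1)/2}$.

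Loughran and Sankaran \cite[Thms~1.1,~1.2]{LS} proved that every class
lifts when $g=3$, and that for $g\ge7$ and large $p$ the Bombieri--Lang
conjecture forces some class not to lift. Their argument gives
$N_g(p)\ll p^{g(g+1)/2-1}$. The published results on subvarieties of
$\cA_g$, recalled in \S\ref{subsec:known}, lower this exponent by less
than $g$. We show that the exponent is in fact almost linear. Put
\[
L(g)=\max\Big\{\frac{m}{\varphi(m)} \;\Big|\; \varphi(m)\le g(2g+1)\Big\},
\qquad \delta(g)=(32L(g)+200)\,g,
\]
where $\varphi$ is Euler's function. Since $m/\varphi(m)\ll\log\log m$,
we have $\delta(g)=O(g\log\log g)$.

\begin{theorem}\label{thm:count}
Assume the Bombieri--Lang conjecture. Then for every $g\ge 1$
\[
p^{3g-3}\ll_g N_g(p)\ll_g p^{\delta(g)}.
\]
\end{theorem}

The lower bound is unconditional and follows easily from \cite{LS}.
The upper bound is eventually far smaller than the number of isogeny
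classes. So we may forget the polarisation, allow isogenies, and even
allow the lift to have much larger dimension.

\begin{theorem}\label{thm:isogeny}
Assume the Bombieri--Lang conjecture. There is an absolute constant
$\varepsilon>0$ with the following property. Let $g\ge3$. Among the
isogeny classes of abelian $g$-folds over $\FF_p$, consider those that
are isogeny factors of the reduction of some abelian variety $A$ over
$\QQ$ with good reduction at $p$ and
\[
\dim A\le \varepsilon g^2/\log\log g .
\]
Their proportion is $O_g(p^{-g^2/8})$. In particular, if $g$ is
sufficiently large then, as $p\to\infty$, almost no isogeny class of
abelian $g$-folds over $\FF_p$ contains the reduction of an abelian
variety over $\QQ$.
\end{theorem}

\subsection{Birational properties of subvarieties}
These statements rest on an unconditional geometric theorem. A large
subvariety of $\cA_g$ need not be of general type, as
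$\cA_1\times\cA_{g-1}$ shows. However, it is never far from being so.

\begin{theorem}\label{thm:quotient}
Let $Z\subset\cA_g$ be an irreducible subvariety over $\CC$. There is a
dominant rational map $Z\dashrightarrow Z'$ to a variety of general
type such that
\[
\dim Z-\dim Z'\le\delta(g).
\]
\end{theorem}

Nothing is assumed about the monodromy or the endomorphisms of the
family, and $Z$ may lie in the singular locus of $\cA_g$. We need this
generality, since we have no control over the components of the Zariski
closure of $\cA_g(\QQ)$.

By \cite[Thm~1.3]{LS}, the space $\cA_g$ is unirational over $\QQ$
exactly when $g\le5$. Theorem~\ref{thm:quotient} measures how badly
unirationality fails for large $g$.

\begin{corollary}\label{cor:unirational}
Over $\QQ$ or over $\CC$, the largest dimension of a unirational
subvariety of $\cA_g$ lies between $3g-3$ and $\delta(g)$.
\end{corollary}

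To prove Theorem~\ref{thm:quotient} we split the generic Mumford--Tate
group of $Z$ into blocks and project $Z$ to each block. The
Ax--Schanuel theorem shows that a projection of large dimension is
transverse to certain Schubert varieties. Their conormal spaces then
give a very positive bundle of top-degree forms on it. The main work is
to show that these forms extend over every divisor whose local
monodromy is not unipotent. That monodromy may permute simple factors
and may have eigenvalues very close to $1$.

\subsection{Rational points}
The link between the geometry and the lifting problem is the following.

\begin{theorem}\label{thm:points}
Assume the Bombieri--Lang conjecture. For every number field $k$, the
Zariski closure of $\cA_g(k)$ has dimension at least $3g-3$ and at most
$\delta(g)$.
\end{theorem}

\subsection{Questions}
We have not optimised the constants, and our upper bounds have content
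only when $g$ exceeds several hundred. More substantially, we fall
short of a linear bound.

\begin{question}
Does Theorem~\ref{thm:quotient} hold with $O(g)$ in place of
$\delta(g)$?
\end{question}

The factor $L(g)$ is needed only in Lemma~\ref{lem:age}. It reflects
the possibility of a local monodromy with eigenvalue $e^{2\pi i/m}$,
where $m$ has many prime factors, in a group that is compact at almost
all real places.

\begin{question}
Can one prove $N_g(p)=o(p^{g(g+1)/2})$ unconditionally for some $g$?
\end{question}

This is a form of a question in \cite[\S1.4]{LS}, which we do not
resolve.

\subsection*{Conventions}
A variety is of general type if a smooth projective model of it is; a
point is of general type. The Bombieri--Lang conjecture is the
assertion that, over any number field, the rational points of a variety
of general type of positive dimension are not Zariski dense. The rank
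of a Lie algebra is its absolute rank. For $\zeta=e^{2\pi i a}$ with
$a\in\RR$, we write $\|\zeta\|$ for the distance from $a$ to $\ZZ$.

\section{Background on moduli}\label{sec:background}

In this section and the next, all varieties are over $\CC$.

\subsection{Known results on subvarieties}\label{subsec:known}
By work of Freitag, Tai~\cite{Tai} and Mumford~\cite{Mum2}, $\cA_g$ is
of general type for $g\ge7$. Weissauer~\cite{Wei} proved the same for
all subvarieties of codimension at most $g-13$. Cadorel~\cite{Cad}
reached codimension $g-12$ for subvarieties not contained in the
singular locus. Uniruled subvarieties of the moduli space of curves
have recently been bounded in~\cite{Cov}.

We take from Weissauer the plan of restricting automorphic tensors to a
subvariety and removing their poles at the cusps with modular forms of
slope close to $12$. The invariant $\nu$ of \S\ref{subsec:age} is a
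variant of the Reid--Tai sum~\cite{Tai}. Using Ax--Schanuel to obtain
transversality is also not new. In \cite{ACZ}, with its appendix by
Gao, this is done in the study of the Betti map and of the
Kodaira--Spencer map evaluated on one differential. In \cite{GMST} the
theorem is used to bound the dimension of compact subvarieties of
$\cA_g$.

\subsection{Blocks}\label{subsec:blocks}
We refer to \cite{Del,Moo} for the standard facts on Mumford--Tate
groups and Shimura varieties used here. Let $V=\QQ^{2g}$, so that
$\cA_g=\Sp_{2g}(\ZZ)\backslash\HH_g$. Let $Z\subset\cA_g$ be closed and
irreducible. Choose an irreducible analytic component $\tZ$ of its
preimage in $\HH_g$, with stabiliser $\Gamma_Z\subset\Sp_{2g}(\ZZ)$.
Let $G$ be the Mumford--Tate group of a very general point of $\tZ$,
let $\fg$ be the Lie algebra of $G^{\mathrm{der}}$, and let
$D_G\subset\HH_g$ be the $G(\RR)^+$-orbit that contains $\tZ$.

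A point of $D_G$ gives a grading
$\fg_\CC=\fg^{-1}\oplus\fg^0\oplus\fg^1$. Every simple ideal of
$\fg_\CC$ is defined over $\RR$, and it is \emph{non-compact} exactly
when the grading is non-trivial on it. Every simple ideal has a
non-compact conjugate under $\Aut(\CC)$.

The group $\Gamma_Z$ normalises $G$, preserves $D_G$ and permutes the
$\QQ$-simple ideals of $\fg$. We call the sum $\fh$ of the ideals in
one orbit a \emph{block}. Then $\fg=\bigoplus\fh$ and
$D_G=\prod D_\fh$. Let $\Gamma\supset\Gamma_Z$ be the subgroup of
$\Sp_{2g}(\ZZ)$ that preserves $D_G$ and each block. The map
$\Gamma\to\Aut(\fg)$ has arithmetic image. Its kernel acts trivially on
$D_G$, so is finite. Hence $\Gamma\cap G^{\mathrm{der}}(\QQ)$ has
finite index in $\Gamma$.

Let $\Gamma_\fh$ be the image of $\Gamma$ in $\Aut(\fh)$. By
\cite{BB,Bor} the maps
\[
\cA_g\longleftarrow\Gamma\backslash D_G\longrightarrow
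\prod_\fh\Gamma_\fh\backslash D_\fh
\]
are quasi-finite morphisms of varieties. The image of $\tZ$ in the
middle term is a component of the preimage of $Z$, and it is birational
to $Z$ because $\Gamma_Z\subset\Gamma$. Let $Y_\fh$ be the closure of
its image in $\Gamma_\fh\backslash D_\fh$. We obtain a rational map
\begin{equation}\label{eq:blocks}
Z\dashrightarrow\prod_\fh Y_\fh
\end{equation}
that is generically finite onto its image and dominates each factor.

The next observation is due to Satake~\cite{Sat}.

\begin{lemma}\label{lem:satake}
Let $\fs\subset\fg_\CC$ be a non-compact simple ideal. Let $W\otimes U$
be the isotypic part of $V_\CC$ belonging to a non-trivial irreducible
$\fs$-module $W$, and suppose that $U\neq 0$. Then the grading element
of $\fs$ has exactly two eigenvalues on $W$, the Hodge filtration of
$W\otimes U$ is induced from $W$, and the other non-compact ideals act
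trivially on $U$.
\end{lemma}
\begin{proof}
The Hodge grading of $V_\CC$ acts on $W\otimes U$ as
$\mu\otimes1+1\otimes\mu'$, where $\mu$ is the grading element of
$\fs$. It has at most two eigenvalues and $\mu$ is not scalar. So $\mu$
has two eigenvalues and $\mu'$ is scalar. Since $\mu'$ induces the
grading on the image of any other simple ideal, the last claim follows.
\end{proof}

Call a block $\fh$ \emph{isotropic} if it contains a non-zero nilpotent
element defined over $\QQ$. Put $w(\fh)=\dim\fh V$ in that case, and
$w(\fh)=0$ otherwise.

\begin{lemma}\label{lem:isotropic}
Let $\fh$ be isotropic. Then exactly one simple ideal of $\fg_\CC$ acts
non-trivially on each irreducible constituent of $\fh V_\CC$. There is
a $\Gamma$-stable lattice $\Lambda\subset\fh V$ that is preserved by
$\exp N$ for every nilpotent $N\in\fh$ with
$\exp(\ad N)\in\Gamma_\fh$.
\end{lemma}
\begin{proof}
A non-zero nilpotent element of a $\QQ$-simple ideal has a non-zero
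component in each real factor, so these factors are non-compact. By
transitivity all simple ideals of $\fh_\CC$ are non-compact. Suppose
that one of them acts non-trivially on the same constituent as another
simple ideal of $\fg_\CC$. Conjugating by $\Aut(\CC)$ we can make the
second ideal non-compact, contradicting Lemma~\ref{lem:satake}.

Let $H\subset\GL(\fh V)$ be the connected group with Lie algebra $\fh$,
and let $\Gamma'$ be the image of $\Gamma$ in $\GL(\fh V)$. By the
first part $H$ is the image of $G^{\mathrm{der}}$, so $H(\QQ)$ has
finite index in $\Gamma'H(\QQ)$. The centraliser $\Phi$ of $\fh$ in
$\Gamma'H(\QQ)$ is therefore a finite normal subgroup. Thus
$\Gamma'\Phi$ preserves a lattice $\Lambda$, and it contains all the
elements $\exp N$ in question.
\end{proof}

In particular the spaces $\fh V$ for distinct isotropic blocks are
independent. Hence
\begin{equation}\label{eq:sums}
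\sum_\fh\rank\fh\le g,\qquad\sum_\fh w(\fh)\le2g.
\end{equation}

\subsection{Ax--Schanuel}
We use the following case of the theorem of Mok, Pila and Tsimerman
\cite[Thm~1.1]{MPT}.

\begin{theorem}\label{thm:AS}
Let $q\colon D\to S$ be the uniformisation of a connected Shimura
variety and let $\Dc$ be the compact dual of $D$. Let $Y\subset S$ and
$\Sigma\subset\Dc$ be irreducible subvarieties. Let
$A\subset\Sigma\cap q^{-1}(Y)$ be an irreducible analytic germ such
that $q(A)$ lies in no proper weakly special subvariety. Then
$\dim A\le\dim Y-\codim\Sigma$.
\end{theorem}

Write $D=\prod D^i$ according to the $\QQ$-simple factors of the
adjoint group. The weakly special subdomains through a Hodge generic
point are the fibres of the projections to subproducts of the $D^i$
\cite[\S4]{Moo}.

\subsection{Hodge bundles}\label{subsec:hodge}
Let $X$ be smooth and projective, and let $E=\sum E_i$ be a simple
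normal crossing divisor. Let $A\to X\setminus E$ be a polarised abelian
scheme with unipotent local monodromies $1+N_i$, where $N_i^2=0$. The
canonical extension of its Hodge bundle is nef \cite{Kaw}. Its
determinant $\lambda_A$ is big if the moduli map is generically finite,
as it comes from an ample class on the Baily--Borel compactification.

\begin{lemma}\label{lem:slope}
Suppose that, for each $i$ in a set $I$, the endomorphism $N_i$ of the
integral homology of a fibre is non-zero and divisible by $m_i\ge 1$.
Then $96\lambda_A-\sum_{i\in I}m_iE_i$ is pseudo-effective.
\end{lemma}
\begin{proof}
By Zarhin's trick~\cite{Zar}, $(A\times A^\vee)^4$ has a principal
polarisation. It satisfies the same hypothesis and has Hodge class
$8\lambda_A$. Consider the resulting rational map from $X$ to the
perfect cone compactification, with its Hodge class $M$ and boundary
$\partial$. The multiplicity of the pullback of $\partial$ along $E_i$
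is the largest $t$ such that the quadratic form of $N_i$ lies in $t$
times the convex hull of the primitive rank one forms. By Barnes and
Cohn~\cite{BC} (see \cite[\S1]{S-B}), this hull contains every non-zero
integral positive semi-definite form. So the multiplicity is at least
$m_i$. Shepherd-Barron~\cite{S-B} proved that $12M-\partial$ is nef.
Pull this class back to a resolution of the map and push it forward to
$X$.
\end{proof}

\section{General type results}\label{sec:gt}

We keep the notation of \S\ref{subsec:blocks} and write $L=L(g)$. Note
that $L\ge3$.

\begin{theorem}\label{thm:block}
If $\dim Y_\fh>(32L+8)\rank\fh+96\,w(\fh)$, then $Y_\fh$ is of general
type.
\end{theorem}

Fix a block satisfying this inequality, and put $Y=Y_\fh$, $D=D_\fh$
and $d=\dim Y$. Let $\tY\subset D$ be the analytic component over $Y$
that contains the image of $\tZ$. It is stable under $\Gamma_Z$, and
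its very general point is Hodge generic in $D$. Let $H$ be the simply
connected group with Lie algebra $\fh$.

\subsection{Classical domains}\label{subsec:classical}
Write $\fh_\CC=\bigoplus_{j\in J}\fh_j$ with $\fh_j$ simple, and
$D=\prod_{j\in J}D_j$, where $D_j$ is a point if $\fh_j$ is compact.
The groups $\Gamma_Z$ and $\Aut(\CC)$ together act transitively on $J$.

Some $D_j$ has dimension greater than $104\rank\fh_j$. By Cartan's
classification, $\fh_j$ is then $\mathfrak{sl}_n$, $\mathfrak{sp}_n$ or
$\mathfrak{so}_n$ with $n\ge10$. Moreover $\Dc_j$ is respectively a
Grassmannian other than projective space, a Lagrangian Grassmannian, or
a spinor variety. In these cases the only irreducible modules on which
the grading element has exactly two eigenvalues are the standard module
$W_j$ and its dual \cite{Sat}, \cite[1.3.9]{Del}. By
Lemma~\ref{lem:satake} and transitivity, for \emph{every} $j\in J$ the
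non-trivial $\fh_j$-constituents of $V_\CC$ are copies of $W_j$ or
$W_j^\vee$, and their number $u$ does not depend on $j$. Put $u'=u$ if
$\fh$ is isotropic and $u'=0$ otherwise. By Lemma~\ref{lem:isotropic},
\begin{equation}\label{eq:sizes}
w(\fh)=u'n|J|,\qquad n|J|\le2\rank\fh.
\end{equation}

For each non-compact $j$, Lemma~\ref{lem:satake} shows that a point of
$\Dc_j$ is a subspace of $W_j$. We describe the cotangent space
$\Omega_j$ at this point, and define an integer $r_j$, as follows.
\begin{enumerate}
\item[(A)] For $\mathfrak{sl}_n$, let $F_j'\subset W_j$ be the subspace
  and $F_j''\subset W_j^\vee$ its annihilator. Then
  $\Omega_j=F_j'\otimes F_j''$. Put $F_j=F_j'\oplus F_j''$ and
  $r_j=\min(\dim F_j',\dim F_j'')$.
\item[(C)] For $\mathfrak{sp}_n$, the subspace $F_j$ is Lagrangian and
  $\Omega_j=\Sym^2F_j$. Put $r_j=n/2$.
\item[(D)] For $\mathfrak{so}_n$, the subspace $F_j$ is isotropic of
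  dimension $n/2$ and $\Omega_j=\bigwedge^2F_j$. Put $r_j=n/2-1$.
\end{enumerate}
In each case there is a product $F_j\times F_j\to\Omega_j$. In type A
we take it to be commutative and zero on $F_j'\times F_j'$ and on
$F_j''\times F_j''$. For compact $j$ put $F_j=0$ and $r_j=0$. Then
$\dim D_j\le nr_j$ for all $j$.

Let
\[
\kappa=\lceil16L\rceil+2+96u'.
\]
By \eqref{eq:sizes} and our hypothesis,
$(\kappa+1)n|J|<d\le n\sum r_j$. So there is a least integer $e$ such
that the numbers $e_j=\min(e,r_j)$ have sum at least $\kappa|J|$, and
then
\begin{equation}\label{eq:average}
\kappa|J|\le\sum_{j\in J}e_j\le(\kappa+1)|J|.
\end{equation}
Since $\Gamma_Z$ acts holomorphically on $D$, it preserves the numbers
$r_j$. Hence the $e_j$ have average at least $\kappa$ on each
$\Aut(\CC)$-orbit in $J$.

A \emph{flag} at a point of $\Dc$ is a collection $x=(x_j)$ of
subspaces $x_j\subset F_j$ of the following shape. In types C and D we
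ask that $\dim x_j=e_j$. In type A we ask that $x_j=x_j'\oplus x_j''$,
where $x_j'\subset F_j'$ and $x_j''\subset F_j''$ have dimensions
$e_j'=\min(e,\dim F_j')$ and $e_j''=\min(e,\dim F_j'')$. Let $\Omega$
denote the cotangent bundle of $\Dc$, or its fibre, and put
\[
C(x_j)=x_j\cdot F_j,\qquad C(x)=\bigoplus_jC(x_j)\subset\Omega,
\qquad c=\dim C(x).
\]
We have $\dim C(x_j)\le ne_j$, so $c<d$ by \eqref{eq:average}. The
points of $\Dc$ at which a given $x$ is a flag form a smooth
irreducible subvariety $\Sigma_x$, a product of smaller Grassmannians
of the same types. Its conormal space is $C(x)$.

\subsection{Transversality}

\begin{lemma}\label{lem:transverse}
For a very general point $z\in\tY$ and a general flag $x$ at $z$, the
restriction map $C(x)\to T_z^\vee\tY$ is injective.
\end{lemma}
\begin{proof}
Write $D=D^1\times\dots\times D^k$ according to the $\QQ$-simple ideals
of $\fh$. These are permuted transitively by $\Gamma_Z$, so $\Sigma_x$
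has codimension $c/k$ in each factor. For $I\subset\{1,\dots,k\}$ let
$d(I)$ be the generic rank of the projection
$\tY\to D^I=\prod_{i\in I}D^i$. This is the dimension of a sum of
subspaces of a general cotangent space of $\tY$, so it is a submodular
function of $I$. Therefore
\[
d(I)\ge\sum_{i\in I}\big(d(\{1,\dots,i\})-d(\{1,\dots,i-1\})\big).
\]
Averaging over the $\Gamma_Z$-translates of $I$ gives
$d(I)\ge|I|d/k\ge|I|c/k$.

On the bundle of flags over the smooth locus of $\tY$, consider the map
$(z,x)\mapsto x$. Choose a point at which it has maximal rank, with $z$
Hodge generic and all projections $\tY\to D^I$ of maximal rank at $z$.
By the constant rank theorem the fibre through $(z,x)$ is a smooth germ
$A\subset\tY\cap\Sigma_x$ with tangent space
$T_z\tY\cap T_z\Sigma_x$.

Let $I$ be the set of those $i$ for which $A\to D^i$ is constant, and
let $I'$ be its complement. Then $A$, viewed in $D^{I'}$, lies in no
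proper weakly special subdomain. Divide $D$ by a product of small
torsion-free arithmetic groups. The image of $\tY$ is algebraic, and
the fibre of its projection to the factors in $I$ has dimension
$d-d(I)$ at the image of $z$. Theorem~\ref{thm:AS}, applied to this
fibre, gives
\[
\dim A\le d-d(I)-|I'|c/k\le d-c.
\]
(This is trivially true if $I'$ is empty.) So $\tY$ and $\Sigma_x$ are
transverse at $z$.
\end{proof}

\subsection{Automorphisms of finite order}\label{subsec:age}
Let $\sigma$ be an automorphism of $\fh_\CC$ of finite order that
preserves the Hodge filtration given by a point $o\in\Dc$. The gradings
that split this filtration form an affine space. By averaging, $\sigma$
preserves one of them, say $\fh_\CC=\fh^{-1}\oplus\fh^0\oplus\fh^1$.
The tangent and cotangent spaces at $o$ are $\fh^{-1}$ and
$\Omega=\fh^1$.

Let $\Omega^{>t}$ be the sum of the eigenspaces of $\sigma$ on $\Omega$
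whose eigenvalue satisfies $\|\zeta\|>t$. Define
\begin{equation}\label{eq:nu}
\nu(\sigma)=\min_x\int_0^{1/2}\dim\big(C(x)\cap\Omega^{>t}\big)\,dt,
\end{equation}
where $x$ runs over the flags at $o$. A general flag attains the
minimum.

Here is a second description. Take an eigenbasis $(\xi_\alpha)$ of
$\Omega$, with eigenvalues $\zeta_\alpha$. Call a set $B$ of indices a
\emph{base for $x$} if the coordinate projection
$C(x)\to\langle\xi_\alpha\mid\alpha\in B\rangle$ is an isomorphism.
This means that $\bigwedge_{\alpha\in B}\xi_\alpha$ occurs in
$\det C(x)$. A base has at least $\dim(C(x)\cap\Omega^{>t})$ elements
with $\|\zeta_\alpha\|>t$. Equality holds for all $t$ if the base is
chosen greedily in increasing order of $\|\zeta_\alpha\|$. Thus
\begin{equation}\label{eq:nubase}
\nu(\sigma)=\min\Big\{\sum_{\alpha\in B}\|\zeta_\alpha\|\;\Big|\;
B\text{ is a base for some }x\Big\}.
\end{equation}
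By \eqref{eq:nubase} we have $\nu(\sigma^k)\le k\nu(\sigma)$ for
$k\ge1$. For a $\sigma$-stable subset $O\subset J$ define $\nu_O$ in
the same way, using only the factors in $O$. By \eqref{eq:nu}, $\nu_O$
is additive in $O$.

\begin{lemma}\label{lem:simple}
Let $\tau$ be a graded automorphism of $\fh_j$ of finite order.
\begin{enumerate}
\item If $\tau$ is inner and has eigenvalue $\zeta$ on $\fh_j$, then
  $\nu_j(\tau)\ge(e_j-2)\|\zeta\|/4$.
\item If $\tau$ is an outer involution, then
  $\nu_j(\tau)\ge e_j(e_j-1)/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $e_j\ge3$. The element $\tau$ lies in a Levi
subgroup, so it is induced by an operator on $F_j$ with an eigenbasis
$(f_a)$ and eigenvalues $e^{2\pi i\alpha_a}$, $\alpha_a\in\RR/\ZZ$. In
type A we take each $f_a$ in $F_j'$ or $F_j''$. The non-zero monomials
$f_af_b$ give an eigenbasis of $\Omega_j$. Since
$\fh_j^0=[\fh_j^{-1},\fh_j^1]$, some monomial $f_{a_0}f_{b_0}$ has
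eigenvalue $\beta$ with $\|\beta\|\ge\|\zeta\|/2$.

Let $\chi$ be the indicator function of $[0,1/2)\subset\RR/\ZZ$. For
$t\in\RR/\ZZ$ define diagonal operators $P$ and $Q$ on $F_j$ with
entries
\[
P_a=\chi(t+\alpha_a),\qquad Q_a=\chi(t-\alpha_a).
\]
Say that $f_af_b$ is \emph{cut} at $t$ if $P_a\ne Q_b$ or $P_b\ne Q_a$.
If this monomial has eigenvalue $\eta$, each of the two conditions
holds on a set of measure $2\|\eta\|$. So it is cut on a set of measure
between $2\|\eta\|$ and $4\|\eta\|$.

Let $M_t(x_j)$ be the span of the elements
\[
(Py)\cdot y'-y\cdot(Qy'),\qquad y,y'\in x_j.
\]
It lies in $C(x_j)$. The bilinear expression takes the value
$(P_a-Q_b)f_af_b$ on $(f_a,f_b)$, so $M_t(x_j)$ also lies in the span
of the cut monomials. Hence every base for $x_j$ contains at least
$\dim M_t(x_j)$ monomials that are cut at $t$.

We claim that if $f_{a_0}f_{b_0}$ is cut at $t$, then
$\dim M_t(x_j)\ge e_j-2$ for general $x_j$. By semicontinuity it is
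enough to check this when $x_j$ is spanned by basis vectors, including
$f_{a_0}$ and $f_{b_0}$. Then $\dim M_t(x_j)$ is the number of cut
monomials in these vectors. Label $f_a$ by $(P_a,Q_a)$, so that a
monomial is uncut exactly when its two labels are reverses of each
other.

In type A, reverse the labels on $x_j''$. The cut monomials become the
edges with differently labelled ends in a complete bipartite graph.
There is at least one, so there are at least $\min(e_j',e_j'')=e_j$. In
types C and D, sort the labels into the classes $\{00\}$, $\{11\}$ and
$\{01,10\}$. If more than one class occurs, at least $e_j-1$ monomials
join different classes, and these are cut. Otherwise the only class is
$\{01,10\}$, since some monomial is cut. Monomials with equal labels
are then cut, and if $k$ vectors have label $01$ there are at least
$\binom k2+\binom{e_j-k}2\ge e_j-2$ of these. This proves the claim.

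There are only finitely many pairs $(P,Q)$, so one general $x_j$ works
for all $t$. Take a base for it that attains \eqref{eq:nubase}, count
its cut monomials and integrate over $t$. We obtain
$4\nu_j(\tau)\ge2\|\beta\|(e_j-2)$, as required.

(2) We may assume that $\fh_j$ is non-compact. A graded outer
automorphism exists only in type A with $\dim F_j'=\dim F_j''$, and it
exchanges the two tensor factors of $\Omega_j$. As $\tau^2=1$, we can
identify $F_j''$ with $F_j'$ so that
$\tau(y\otimes y')=\pm y'\otimes y$. Now $C(x_j)$ contains
$x_j'\otimes x_j'$, whose $(-1)$-eigenspace has dimension at least
$e_j(e_j-1)/2$. Apply \eqref{eq:nu}.
\end{proof}

A given factor may see only eigenvalues very close to $1$, and the
factors that see their larger conjugates may be compact. The choice of
$e$ in \eqref{eq:average} compensates for this.

\begin{lemma}\label{lem:age}
If $\sigma\ne1$ is defined over $\QQ$, then $\nu(\sigma)\ge1$.
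\end{lemma}
\begin{proof}
Choose a $\sigma$-orbit $O_1\subset J$ such that $\sigma$ is
non-trivial on $\fh_{O_1}=\bigoplus_{j\in O_1}\fh_j$. Let $\ell$ be its
length and let $O_1,\dots,O_f$ be its distinct $\Aut(\CC)$-conjugates.
These are again $\sigma$-orbits. Their union $J_0$ is stable under
$\Aut(\CC)$, so
\begin{equation}\label{eq:J0}
\sum_{j\in J_0}e_j\ge\kappa f\ell.
\end{equation}
The outer automorphism group of $\fh_j$ has order at most $2$, so
$\tau=\sigma^{2\ell}$ is inner on $\fh_j$ for all $j\in J_0$.

Suppose first that $\tau$ has an eigenvalue of order $m>1$ on
$\fh_{O_1}$, and hence on each $\fh_{O_i}$. We have
$\varphi(m)\le\dim\fh\le g(2g+1)$, so $m\le L\varphi(m)$. The
characteristic polynomial of $\tau$ on $\fh_{O_i}$ is defined over a
number field of degree $f$. It therefore has at least $\varphi(m)/f$
distinct primitive $m$th roots of unity among its roots. At most $2am$
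non-trivial $m$th roots of unity satisfy $\|\zeta\|\le a$, so one of
these roots has
\[
\|\zeta\|\ge\frac{\varphi(m)}{2fm}\ge\frac1{2fL}.
\]
As $\tau$ commutes with $\sigma$, this eigenvalue occurs on $\fh_j$ for
every $j\in O_i$. Lemma~\ref{lem:simple}(1) and \eqref{eq:J0} give
\[
\nu(\sigma)\ge\frac{\nu(\tau)}{2\ell}
\ge\frac1{2\ell}\sum_{j\in J_0}\frac{e_j-2}{8fL}
\ge\frac{\kappa-2}{16L}\ge1.
\]

Suppose now that $\tau$ is trivial on every $\fh_{O_i}$. By
\eqref{eq:J0} there is $j\in J_0$ with $e_j\ge\kappa\ge50$. If $\ell=1$
then $\sigma$ is an involution of $\fh_j$, and either part of
Lemma~\ref{lem:simple} gives $\nu(\sigma)\ge1$. Let $\ell\ge2$. For
$0<i<\ell$ and any flag $x$, the space $\sigma^{-i}C(x_{\sigma^ij})$
has the form $C(y_j)$ for another flag $y$. Its intersection with
$C(x_j)$ contains $x_j\cdot y_j$, so has dimension at least $e_j-1$.
For $\xi$ in this intersection, $\xi-\sigma^i\xi$ lies in
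$C(x)\cap\Omega^{>0}$. As $i$ varies, these elements span a space of
dimension at least $(\ell-1)(e_j-1)$. On the orbit of $j$ every
eigenvalue $\zeta\ne1$ has $\|\zeta\|\ge1/(2\ell)$. Hence
$\nu(\sigma)\ge(\ell-1)(e_j-1)/(2\ell)\ge1$.
\end{proof}

\subsection{The canonical class}\label{subsec:canonical}
An element of $\Gamma_\fh$ that fixes a Hodge generic point commutes
with all inner automorphisms of $\fh$, so is trivial. Thus $\Gamma_\fh$
acts freely above a smooth dense open subset $Y^\circ\subset Y$. Let
$\bY$ be a smooth projective compactification of $Y^\circ$ with simple
normal crossing boundary.

Choose a neat arithmetic subgroup $\Gamma_0\subset H(\QQ)$ whose image
in $\Sp(V)$ lies in $\Gamma$. Let $X^\circ$ be a component of the
preimage of $Y^\circ$ in $\Gamma_0\backslash D$. Extend the finite
\'etale map $X^\circ\to Y^\circ$ to a morphism $\pi\colon X\to\bY$,
with $X$ smooth and projective and $E=X\setminus X^\circ$ a simple
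normal crossing divisor. Fixing a point in the domains of the other
blocks embeds $D$ equivariantly in $\HH_g$. This gives a polarised
abelian scheme $A\to X^\circ$ with generically finite moduli map. Its
local monodromies are unipotent because $\Gamma_0$ is neat.

Every $H_\CC$-equivariant vector bundle $\cE$ on $\Dc$ gives a bundle
on $X^\circ$ with a canonical extension $[\cE]$ to $X$ (compare
\cite{Mum1}). We recall the construction. Locally let
$E=\{s_1\cdots s_k=0\}$, let $\exp N_1,\dots,\exp N_k$ be the
monodromies, and let $\phi$ be the multivalued period map to $D$. By
the nilpotent orbit theorem~\cite{Sch},
\[
\psi=\exp\Big(-\sum_a\frac{\log s_a}{2\pi i}N_a\Big)\cdot\phi
\]
extends to a holomorphic map to $\Dc$, and $[\cE]=\psi^*\cE$. This is
exact and compatible with tensor operations. The derivative of $\phi$
extends to a map $[\Omega]\to\Omega^1_X(\log E)$, which is surjective
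on $X^\circ$.

\begin{lemma}\label{lem:nef}
The bundles $[F_j]$ and $[\Omega]$ are nef. Put $\lambda_j=\det[F_j]$
in types C and D, and $\lambda_j=\det[F_j']\cong\det[F_j'']$ in type A.
Then $\lambda=\sum_j\lambda_j$ satisfies $u\lambda\equiv\lambda_A$. In
particular $\lambda$ is big.
\end{lemma}
\begin{proof}
A representation of $H$ on which the non-compact ideals act trivially
gives a unitary local system. Its unipotent local monodromies are
trivial, so it extends to a unitary flat bundle on $X$. By
Lemma~\ref{lem:satake} the Hodge bundle of $A$ is the direct sum of
such a bundle and, for each non-compact $j$, of $[F_j]\otimes U_j$
with $U_j$ unitary flat of rank $u$. In type A the last summand is
replaced by $[F_j']\otimes U_j'\oplus[F_j'']\otimes U_j''$. Here $U_j'$
and $U_j''$ both have rank $u/2$, since $V$ is self-dual. Taking
determinants gives $u\lambda\equiv\lambda_A$. The Hodge bundle is nef
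and $[F_j]$ is a summand of $([F_j]\otimes U_j)\otimes U_j^\vee$, so
$[F_j]$ is nef; type A is the same. Finally $[\Omega]$ is a quotient of
$\bigoplus[F_j]^{\otimes2}$.
\end{proof}

Let $\cW\subset\bigwedge^c\Omega$ be the equivariant subbundle spanned
by the lines $\det C(x)$, and let
$\cV=\cW\wedge\bigwedge^{d-c}\Omega\subset\bigwedge^d\Omega$. Pulling
back forms gives a map
\[
\rho\colon[\cV]\longrightarrow\cO_X(K_X+E),
\]
which is non-zero by Lemma~\ref{lem:transverse}.

\begin{lemma}\label{lem:positive}
The bundle $[\cV]\otimes\cO_X(-\kappa\lambda)$ is nef.
\end{lemma}
\begin{proof}
Fix a non-compact $j$. In types C, D and A the quotient
$\Omega_j/C(x_j)$ is $\Sym^2(F_j/x_j)$, $\bigwedge^2(F_j/x_j)$ and
$(F_j'/x_j')\otimes(F_j''/x_j'')$ respectively. So, in additive
notation, $\det C(x_j)$ equals
\begin{align*}
&e_j\det F_j+(n/2-e_j+1)\det x_j,\\
&e_j\det F_j+(n/2-e_j-1)\det x_j,\\
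&e_j''\det F_j'+e_j'\det F_j''
+(\dim F_j''-e_j'')\det x_j'+(\dim F_j'-e_j')\det x_j''.
\end{align*}
All the coefficients are non-negative. The dual of the space of
sections of a non-negative power of the Pl\"ucker line bundle on a
Grassmannian of subspaces of $F$ is a direct summand of a tensor power
of $F$. It follows that $[\cW]$ is a quotient of the tensor product of
a nef bundle and $\cO_X(\sum_jk_j\lambda_j)$, where $k_j=e_j$ in types
C and D and $k_j=e_j'+e_j''$ in type A.

In types C and D the numbers $e_j$ are equal for all non-compact $j$,
so $k_j\ge\kappa$ by \eqref{eq:average}. In type A we have
$k_j\ge\min(e,n)\ge\max_ie_i\ge\kappa$. The $\lambda_j$ and $[\Omega]$
are nef, so the lemma follows.
\end{proof}

Let $E_1,\dots,E_q$ be the components of $E$ that $\pi$ does not
contract, and let $m_i$ be the ramification index along $E_i$. The
monodromy around $\pi(E_i)$ is a quasi-unipotent element of
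$\Gamma_\fh$. Write it as $\sigma\exp(\ad N)$, where
$\sigma\in\Aut(\fh)$ is rational and of finite order, and $N\in\fh$ is
nilpotent and fixed by $\sigma$. Then $\sigma^{m_i}=1$, and the
monodromy around $E_i$ is $\exp(m_iN)$. Call $E_i$ a \emph{cusp} if
$\sigma=1$ and $N\ne0$.

\begin{lemma}\label{lem:vanishing}
If $E_i$ is not a cusp, then $\rho$ vanishes to order at least $m_i$
along $E_i$.
\end{lemma}
\begin{proof}
Put $m=m_i$. Near a general point of $E_i$ choose coordinates $(s,y)$
in which $\pi$ is $(s,y)\mapsto(t,y)$ with $t=s^m$. Then
$\psi=\exp(-\frac{\log t}{2\pi i}N)\cdot\phi$ satisfies
\[
\psi(e^{2\pi i/m}s,y)=\sigma\psi(s,y).
\]
If $\sigma=1$ and $N=0$, then $\phi=\psi$ is a holomorphic function of
$(t,y)$. So every pulled-back $d$-form is a multiple of
$dt\wedge dy=ms^m\frac{ds}s\wedge dy$, as required.

Suppose that $\sigma\ne1$. It fixes $o=\psi(0,0)$, and we use the
notation of \S\ref{subsec:age}. Write $\psi=\exp(v)\cdot o$ with
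$v=v(s,y)\in\fh^{-1}$. Trivialise the equivariant bundles near $o$ by
the abelian group $\exp(\fh^{-1})$, so that $\cV$ becomes a constant
subspace of $\bigwedge^d\Omega$. The map
$[\Omega]\to\Omega^1_X(\log E)$ is then $\xi\mapsto\xi(\theta)$, where
\[
\theta=dv+N(v)\frac{dt}{2\pi i\,t}
\]
and $N(v)\in\fh^{-1}$ is the value at $v$ of the vector field given by
$N$. Since $\sigma$ fixes $N$, the rotation $s\mapsto e^{2\pi i/m}s$
takes $\theta$ to $\sigma\theta$. The forms $ds/s$ and $dy$ are
invariant under this rotation. So if $\xi_\alpha\in\Omega$ has
eigenvalue $\zeta_\alpha$, the logarithmic form $\xi_\alpha(\theta)$ is
divisible by $s^{m\|\zeta_\alpha\|}$. By \eqref{eq:nubase}, the image
of $\cW$, and hence that of $\cV$, is divisible by $s^{m\nu(\sigma)}$.
Now apply Lemma~\ref{lem:age}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:block}}
A line bundle that receives a non-zero map from a nef vector bundle is
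pseudo-effective, because the image becomes a nef line bundle on a
blow-up. By Lemmas~\ref{lem:positive} and~\ref{lem:vanishing}, the
class
\begin{equation}\label{eq:first}
K_X+E-\sum_{E_i\text{ not a cusp}}m_iE_i-\kappa\lambda
\end{equation}
is therefore pseudo-effective. We claim that so is
\begin{equation}\label{eq:second}
96u'\lambda-\sum_{E_i\text{ a cusp}}m_iE_i.
\end{equation}
If $\fh$ is not isotropic there are no cusps. Otherwise, the lattice
$\Lambda$ of Lemma~\ref{lem:isotropic} in the sub-Hodge structure
$\fh V$ defines a polarised abelian scheme on $X^\circ$. Its Hodge
class is numerically $u\lambda$, since the complement of $\fh V$ is
constant. At a cusp, $N^2=0$ on $V$, so $N=\exp N-1$ preserves
$\Lambda$. The monodromy around $E_i$ is $1+m_iN$, and the claim
follows from Lemma~\ref{lem:slope}.

By the ramification formula, $K_X+E-\sum_im_iE_i$ differs from
$\pi^*K_{\bY}$ by a divisor that $\pi$ contracts. Adding
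\eqref{eq:first} and \eqref{eq:second} and pushing forward, we find
that
\[
(\deg\pi)K_{\bY}-(\kappa-96u')\pi_*\lambda
\]
is pseudo-effective. Since $\kappa>96u'$ and $\pi_*\lambda$ is big,
$K_{\bY}$ is big. \qed

\subsection*{Proof of Theorem \ref{thm:quotient}}
We may assume that $Z$ is closed. Let $Z'$ be the closure of the image
of $Z$ in the product of those $Y_\fh$ that satisfy the hypothesis of
Theorem~\ref{thm:block}. By \eqref{eq:blocks}, $\dim Z-\dim Z'$ is at
most the sum of the dimensions of the remaining $Y_\fh$. By
\eqref{eq:sums} this sum is at most $(32L+8)g+192g=\delta(g)$.

It remains to see that a subvariety $Z'$ of a product of varieties of
general type is of general type if it dominates each factor. We use
induction on the number of factors. The image $Z''$ of $Z'$ in the
product of all factors but the first is of general type. The components
of the general fibres of the first projection form a family of
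subvarieties covering $Z''$, so they are of general type too. We
conclude by Stein factorisation and the additivity of Kodaira dimension
over a base of general type~\cite{Vie}. \qed

\section{Arithmetic applications}\label{sec:arithmetic}

\subsection{Families over rational varieties}
All our lower bounds come from one construction.

\begin{lemma}\label{lem:family}
There is a family of $g$-dimensional ppavs over a dense open subset $T$
of an affine space over $\QQ$ whose image in $\cA_g$ has dimension at
least $3g-3$.
\end{lemma}
\begin{proof}
For each $b\le5$ there is a family over such a base that dominates
$\cA_b$. For $b\le3$ take Jacobians of plane cubics, of curves of genus
$2$ and of plane quartics. For $b=4,5$ take the families of Prym
varieties in \cite[\S\S3.3--3.4]{LS}. Write $g=5a+b$ with $0\le b\le4$.
The product map $\cA_5^a\times\cA_b\to\cA_g$ has finite fibres, and
$15a+b(b+1)/2\ge3g-3$.
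\end{proof}

A unirational variety dominates no variety of general type of positive
dimension. So Corollary~\ref{cor:unirational} follows from
Lemma~\ref{lem:family} and Theorem~\ref{thm:quotient}. \qed

\subsection*{Proof of Theorem \ref{thm:points}}
Lemma~\ref{lem:family} gives the lower bound. Let $Z$ be an irreducible
component of the closure of $\cA_g(k)$. Then $Z(k)$ is dense in $Z$, so
$Z$ is geometrically irreducible. Suppose that $\dim Z>\delta(g)$. By
Theorem~\ref{thm:quotient} there is a dominant rational map from
$Z_\CC$ to a smooth projective variety $Z'$ of general type and of
positive dimension. Spread out this map, together with a birational
pluricanonical map of $Z'$, over a finitely generated $k$-algebra, and
specialise at a general closed point. We obtain the same situation over
a finite extension $k'$ of $k$. But then $Z'(k')$ is Zariski dense,
contrary to the Bombieri--Lang conjecture. \qed

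\subsection*{Proof of Theorem \ref{thm:count}}
Let $\mathcal Z$ be the closure of $\cA_g(\QQ)$ in the coarse moduli
scheme over $\ZZ$. Its fibres have dimension at most $\delta(g)$ by
Theorem~\ref{thm:points}, so $|\mathcal Z(\FF_p)|\ll_gp^{\delta(g)}$ by
\cite{LW}. The moduli point of a ppav that lifts to $\QQ$ lies in
$\mathcal Z(\FF_p)$. The number of $\FF_p$-forms of a ppav is at most
the order of its geometric automorphism group. This is bounded in terms
of $g$, since that group acts faithfully on the $3$-torsion or the
$4$-torsion. The upper bound follows.

For the lower bound, take $T$ as in Lemma~\ref{lem:family}. After
shrinking $T$ we can spread the family out over an open subset of
affine space over $\ZZ[1/M]$, for some $M$, in such a way that all
fibres of the moduli map have dimension at most $\dim T-(3g-3)$. For
large $p$ the image of $T(\FF_p)$ then has $\gg_gp^{3g-3}$ elements.
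Every point of $T(\FF_p)$ lifts to $T(\ZZ_{(p)})$, so the corresponding
ppavs lift to $\QQ$. For the finitely many remaining primes it is
enough that $N_g(p)\ge1$. \qed

\subsection*{Proof of Theorem \ref{thm:isogeny}}
Let $A$ be an abelian variety over $\QQ$ of dimension $a\le h$ with
good reduction at $p$. By \cite{Zar}, $(A\times A^\vee)^4$ has a
principal polarisation over $\QQ$. Its reduction is isogenous to the
eighth power of the reduction of $A$, and so determines the isogeny
class of the latter. An isogeny class of dimension at most $h$ has at
most $2^h$ isogeny factors. By Theorem~\ref{thm:count}, the number of
isogeny classes that arise as such factors is thus at most
\[
2^h\sum_{a\le h}N_{8a}(p)\ll_hp^{\delta(8h)}.
\]
Since $\delta(8h)=O(h\log\log8h)$, there is an absolute
$\varepsilon>0$ such that $\delta(8h)\le g^2/8$ whenever $g\ge3$ and
$1\le h\le\varepsilon g^2/\log\log g$. On the other hand, DiPippo and
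Howe \cite[Thm~1.1]{DH} show that there are $\gg_gp^{g(g+1)/4}$ isogeny
classes of abelian $g$-folds over $\FF_p$. The proportion is therefore
$O_g(p^{-g^2/8})$. For the last assertion, note that
$g\le\varepsilon g^2/\log\log g$ when $g$ is large. \qed

\end{document}
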